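\documentclass[a4paper,11pt]{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{assumption}[theo]{Assumption}
\theoremstyle{remark}
\newtheorem{rmq}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\va}{\varphi}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\dv}{div}

\title{Global well-posedness of the Euler-Korteweg system with vanishing capillarity:
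the sharp threshold in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In dimension $3$, small solutions of the compressible Euler equations develop shocks, whereas
small irrotational solutions of the Euler-Korteweg system with a fixed capillarity are global.
We determine how weak the capillarity can be and still prevent the steepening of the wave.
For a capillarity of size $\ka^2$, we prove global well-posedness and scattering for irrotational
data of size $\ve\leq c/\log(2/\ka)$. Earlier global results require $\ve$ to be smaller than a
power of $\ka$. For compactly supported data we find the exact threshold. The solution remains of
size $\ve$ in high norms if $\ve\log\ka^{-2}$ stays below the blow-up time of an explicit Burgers
equation, and it does not otherwise. Below the threshold, the scattering map converges to the
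Burgers flow. As a consequence, long waves of the Gross-Pitaevskii equation with arbitrarily large
energy never create vortices. The proof combines a gauged energy estimate, local energy decay and
dispersion in the radial direction.
\end{abstract}

\renewcommand{\abstractname}{R\'esum\'e}
\begin{abstract}
Pour une capillarit\'e de taille $\ka^2$, on montre que le syst\`eme d'Euler-Korteweg en dimension
$3$ est globalement bien pos\'e pour des donn\'ees irrotationnelles de taille
$\ve\leq c/\log(2/\ka)$. Pour des donn\'ees \`a support compact, le seuil exact de r\'egularit\'e
uniforme est donn\'e par le temps d'explosion d'une \'equation de Burgers, dont le flot d\'ecrit
aussi la limite de l'op\'erateur de scattering.
\end{abstract}

\tableofcontents

\section{Introduction}
We consider the Euler-Korteweg system with a parameter $0<\ka\leq 1$ in front of the capillary forces:
\begin{equation}\label{EK}
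\left\{
\begin{array}{l}
\p_t\rho+\dv(\rho u)=0,\qquad (t,x)\in\R^+\times\R^3,\\[1mm]
\p_tu+u\cdot\n u+\n g(\rho)=\ka^2\n\Big(K(\rho)\Delta\rho+\frac12K'(\rho)|\n\rho|^2\Big),\\[1mm]
(\rho,u)|_{t=0}=(\rho_0,u_0).
\end{array}\right.
\end{equation}
The unknowns are the density $\rho$ and the velocity $u$. The pressure $p$ is given by
$p'=\rho g'$, and $\ka^2K(\rho)$ is the capillary coefficient. For $\ka=0$ these are the
compressible Euler equations. For $K=1/\rho$, $g=\rho-1$ and $u=\n\phi$, the function
$\psi=\sqrt\rho\,e^{i\phi/2\ka}$ solves the semiclassical Gross-Pitaevskii equation
\begin{equation}\label{GP}
2i\ka\p_t\psi+2\ka^2\Delta\psi=(|\psi|^2-1)\psi.
\end{equation}
The dilation $(t,x)\mapsto(t,x)/\ka$ brings the parameter back to $1$ and turns data of unit
wavelength into waves of length $1/\ka$. The vanishing capillarity, semiclassical and long wave
regimes are thus one and the same problem.

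Near the state $(\rho,u)=(1,0)$, the cases $\ka=0$ and $\ka=1$ behave in opposite ways. In the
first, arbitrarily small data lead to shocks. In the second, Audiard and Haspot \cite{AH} proved
that small irrotational data give global solutions that scatter. This article answers the question
left between the two: \emph{for data of amplitude $\ve$, how small can $\ka$ be if the solution is
to remain uniformly smooth for all time?} The results are theorems \ref{thlog} and \ref{thsharp}.
They rely on the local theory of Benzoni-Gavage, Danchin and Descombes, which we use for each
fixed $\ka$.

\begin{theo}[\cite{BDD}]\label{thloc}
Let $s>5/2$ and $(\rho_0-1,u_0)\in H^{s+1}\times H^s$ with $\inf\rho_0>0$. Then \eqref{EK} has a
unique maximal solution with $(\rho-1,u)\in C([0,T_{\max}),H^{s+1}\times H^s)$ and $\rho>0$.
If $u_0$ is irrotational, so is $u$. In that case the solution extends beyond a finite time $T$
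whenever $\rho$ stays in a compact subset of $(0,\infty)$ on $[0,T)$ and
$\int_0^T(\|\Delta\rho\|_\infty+\|\dv u\|_\infty)dt<\infty$.
\end{theo}

\paragraph{Shocks for the Euler equations}
Blow-up for small data goes back to Sideris \cite{Sid}. An acoustic wave of amplitude $\ve$ decays
like $\ve/t$, and its profile evolves by a Burgers equation in the slow time $\tau=\ve\log t$.
Let $\tau_*$ be the blow-up time of that equation. For quasi-linear wave equations, John \cite{John}
and H\"ormander \cite{Hor} showed that the lifespan satisfies
$\liminf\ve\log T_\ve\geq\tau_*$, and Alinhac \cite{Ali} proved equality for generic data.
The shock itself is described by Christodoulou \cite{Chr}.

\paragraph{Known results for small capillarity}
Global results are available for fixed $\ka$: those of Gustafson, Nakanishi and Tsai \cite{GNT} and
of Guo, Hani and Nakanishi \cite{GHN} for \eqref{GP}, the latter for data with angular regularity,
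and that of \cite{AH} for general $K$ and $g$. All of them assume at least that the energy is small
after dilation to $\ka=1$. For a fixed profile of amplitude $\ve$ this means
$\ve\lesssim\ka^{3/2}$, and the weighted norm of \cite{AH} requires $\ve\lesssim\ka^{5/2}$.

The results that allow larger amplitudes hold on finite time intervals. Grenier \cite{Gre} justified
the semiclassical limit while the Euler solution is smooth. B\'ethuel, Danchin and Smets \cite{BDS}
studied the regime $\ve\sim\ka$ for \eqref{GP} with Sobolev data, and bounded from below the time at
which a first vortex may appear by a negative power of $\ka$. Benzoni-Gavage and Chiron \cite{BC}
treated long waves for \eqref{EK}; see also the recent lifespan bounds of Kurabe, Takada and
Yoshizawa \cite{KTY}. To our knowledge it was not known whether vortices ever appear in the regime of
\cite{BDS} in dimension $3$, even for smooth compactly supported profiles.

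\paragraph{Gauged energies and dispersion}
The linearized system has the dispersion relation $|\xi|\sqrt{1+\ka^2|\xi|^2}$, which departs from
that of sound only after a time of order $\ka^{-2}$. This suggests comparing $\ve\log\ka^{-2}$ with
$\tau_*$.

We take from \cite{AH} the central idea of the proof. The gauge of \cite{BDD} removes the loss of
derivatives, and an additional term in the energy cancels the quadratic contribution of the pressure.
The variation of the high order energy is then purely cubic, and it can be controlled by dispersive
estimates in which losing derivatives is harmless. Energy estimates that are uniform in $\ka$ also
appear in \cite{BC}. The other tools of \cite{AH}, normal forms and space-time resonances, are poorly
suited to our problem, because for parallel waves they divide by a phase of size $\ka^2$.

\paragraph{Local energy decay}
We replace those tools by the method of Keel, Smith and Sogge \cite{KSS}, in the quasi-linear form of
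Metcalfe and Sogge \cite{MS}. It uses only translations, rotations and a Morawetz estimate. Each dyadic
shell $|x|\sim R$ then contributes $O(\ve^3)$ to the energy, which for the wave equation gives almost
global existence. Two observations take us further.
\begin{itemize}
\item One-dimensional dispersion in the radial variable improves the contribution of a shell by
$(\ka^2R)^{-1/8}$. Hence only $O(\log\ka^{-2})$ shells count, however long the time interval.
\item The Morawetz functional is bounded by the conserved energy with constant exactly $1$, up to cubic
terms, and an outgoing wave nearly saturates this bound. Once the wave has left a ball, almost no
energy can return to it. This lets us join the Burgers regime to the dispersive regime without losing
the constant $\tau_*$.
\end{itemize}

\paragraph{Plan of the article}
Section \ref{secres} contains the statements and the tools. The energy and local energy estimates are
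proved in section \ref{secen}, and global well-posedness under the logarithmic condition in section
\ref{seclog}. Section \ref{secbur} follows the solution up to the dispersive time by means of the Burgers
equation. Section \ref{secend} treats later times and completes the proof of the sharp threshold. The
linear estimates are proved in the appendix.

\section{Main results and tools}\label{secres}
\paragraph{The results}
\begin{assumption}
The functions $g$ and $K$ are smooth on $(0,\infty)$, with $K>0$ and $g'(1)>0$. After a change of
units, $g(1)=0$ and $g'(1)=K(1)=1$.
\end{assumption}
Let $\Omega=x\wedge\n$, and let $\Omega^\gamma$ denote any product of $|\gamma|$ components of
$\Omega$. We give $\p^\beta\Omega^\gamma$ the \emph{weight} $|\beta|+2|\gamma|$ and set
\[
|f|_j(x)=\sum_{|\beta|+2|\gamma|\leq j}|\p^\beta\Omega^\gamma f(x)|,\qquad
\|f\|_{\cH^j}=\big\||f|_j\big\|_{L^2},
\]
componentwise for vectors. For $u=\n\phi$ we use the unknowns
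\[
l=\int_1^\rho\sqrt{K(s)/s}\,ds,\qquad U=(l,u,\ka\n l),\qquad \Psi=\la\ka D\ra l+i|D|\phi .
\]
For small solutions, the $\cH^{20}$ norms of $U$, $\Psi$ and $(\rho-1,u,\ka\n\rho)$ are equivalent,
uniformly in $\ka$. The linearized equation is $\p_t\Psi+iH\Psi=0$, where $H=|D|\la\ka D\ra$. We say
that a global solution \emph{scatters} to $\Psi_+$ if $e^{itH}\Psi(t)\to\Psi_+$ in $\cH^{18}$ as
$t\to+\infty$.

\begin{theo}\label{thlog}
There exist $c,C>0$, depending only on $g$ and $K$, with the following property. If $0<\ka\leq1$, $u_0$
is irrotational and
\[
\|U(0)\|_{\cH^{20}}\leq\frac{c}{\log(2/\ka)},
\]
then the solution of \eqref{EK} is global, scatters, and satisfies
$\sup_{t\geq0}\|U(t)\|_{\cH^{20}}\leq C\|U(0)\|_{\cH^{20}}$.
\end{theo}

To state the exact threshold, fix $\sigma_0,\phi_0\in C_c^\infty(\R^3)$ and consider the data
\begin{equation}\label{data}
\rho_0=1+\ve\sigma_0,\qquad u_0=\ve\n\phi_0 .
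\end{equation}
For $(q,\omega)\in\R\times\Sp$, Friedlander's radiation field is
\[
V_0(q,\omega)=-\frac1{4\pi}\Big(\int_{x\cdot\omega=q}\sigma_0+\p_q\int_{x\cdot\omega=q}\phi_0\Big).
\]
Let $w(\tau,q,\omega)$ solve the Burgers equation
\begin{equation}\label{burgers}
\p_\tau w+\alpha w\,\p_qw=0,\qquad w|_{\tau=0}=\p_qV_0,\qquad \alpha=\frac{3+g''(1)}2 .
\end{equation}
It is smooth exactly for $\tau<\tau_*$, where $1/\tau_*=\max(-\alpha\p_q^2V_0)$. The time $\tau_*$ is
finite unless $\alpha=0$ or the data vanish.

We write $x=r\omega$. By Lax and Phillips \cite{LP}, for every $w\in L^2(\R\times\Sp)$ there is a unique
finite energy solution of $\p_t\sigma+\Delta\phi=\p_t\phi+\sigma=0$ such that
\begin{equation}\label{LP}
\big\|(\sigma,\n\phi)(t)-r^{-1}w(r-t,\omega)(1,\omega)\big\|_{L^2}\longrightarrow0
\quad\text{as }t\to+\infty.
\end{equation}
We set $\mathcal W[w]=\sigma(0)+i|D|\phi(0)$. In particular
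$\mathcal W[w(0)]=\sigma_0+i|D|\phi_0$.

\begin{theo}\label{thsharp}
Consider \eqref{EK} with the data \eqref{data}.
\begin{enumerate}
\item For every $\tau<\tau_*$ there exist $\ve_0,M>0$ such that, if $\ve\leq\ve_0$ and
$\ve\log\ka^{-2}\leq\tau$, the solution is global, scatters, and satisfies
$\sup_{t\geq0}\|U(t)\|_{\cH^{20}}\leq M\ve$.
\item If $\ve\to0$ and $\ve\log\ka^{-2}\to\tau\in(0,\tau_*)$, then
$\ve^{-1}\Psi_+\to\mathcal W[w(\tau)]$ in $L^2$.
\item If $\tau_*<\infty$, $\ve\to0$ and $\liminf\ve\log\ka^{-2}\geq\tau_*$, then
\[
\ve^{-1}\sup_{t<\min(T_{\max},\,e^{\tau_*/\ve})}\big\||x|\n u(t)\big\|_{L^\infty}\longrightarrow\infty .
\]
In particular the bound in {\rm 1.} fails for every $M$.
\end{enumerate}
\end{theo}

\begin{coro}\label{corGP}
Let $\sigma_0,\phi_0$ be real Schwartz functions. There exist $c,C>0$ such that, for $0<\ka\leq1$ and
$\ve\leq c/\log(2/\ka)$, the solution of
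\[
2(i\p_t+\Delta)\psi=(|\psi|^2-1)\psi,\qquad
\psi(0,x)=\sqrt{1+\ve\sigma_0(\ka x)}\;e^{i\ve\phi_0(\ka x)/2\ka},
\]
satisfies $\big||\psi|^2-1\big|\leq C\ve\leq1/2$ on $\R^+\times\R^3$, and its hydrodynamic variables scatter.
\end{coro}

\begin{rmq}
The energy of these data is of order $\ve^2\ka^{-3}$, which is unbounded in the allowed range. That
range contains the regime $\ve\sim\ka$ of \cite{BDS}. Unlike \cite{BDS}, we need angular regularity.
Theorem \ref{thlog} involves no other weight in $x$.
\end{rmq}

\begin{rmq}
Point 3 shows that the logarithm in theorem \ref{thlog} cannot be improved when $\alpha\ne0$. It concerns
the loss of uniform regularity. Above the threshold one expects a dispersive shock, and we make no claim
on whether the solution then blows up or remains global with large derivatives.
\end{rmq}

\paragraph{Notations and tools}
Implicit constants never depend on $\ka$, $\ve$, $R$ or the time interval. We write
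$B_R=\{|x|\leq R\}$, $A_1=B_2$, and $A_R=\{R\leq|x|\leq2R\}$ for $R=2,4,8,\dots$. Sums over $R$ are dyadic.

\subparagraph{Functional spaces}
The commutators $[\Omega,\p]$ are combinations of derivatives, so the order of the factors in
$\p^\beta\Omega^\gamma$ does not matter in the definition of $|f|_j$. Moreover $\Omega$ commutes with
radial Fourier multipliers, and
$\Omega(\n f\cdot\n h)=\n\Omega f\cdot\n h+\n f\cdot\n\Omega h$. Sobolev's embedding in the variables
$r$ and $\omega$ gives
\begin{equation}\label{sob}
\|f\|_{L^\infty(A_R)}\lesssim R^{-1}\big\||f|_5\big\|_{L^2(B_{4R})},\qquad\text{hence}\qquad
\la x\ra|f|_{11}\lesssim\|f\|_{\cH^{16}}.
\end{equation}
Since $\|f\|_{\cH^{2j}}\sim\|(1-\Delta+\sqrt{-\Delta_{\Sp}})^jf\|_{L^2}$, the spectral theorem gives
\begin{equation}\label{interp}
\|f\|_{\cH^{16}}\lesssim\|f\|_{L^2}^{1/5}\|f\|_{\cH^{20}}^{4/5}.
\end{equation}

\subparagraph{Products}
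Suppose that $|U|_{11}$ is small. Consider a smooth function of $l$ multiplied by at least two factors
$\p^\beta\Omega^\gamma U$, whose weights are each at most $20$ and add up to at most $22$. At most one
factor has weight above $11$, so this product is $O(|U|_{11}|U|_{20})$. We call such terms, and finite
sums of them, \emph{admissible}.

\subparagraph{Dispersion for the group $e^{-itH}$}
The next lemma is proved in the appendix.
\begin{lemma}\label{lemlin}
Uniformly in $0<\ka\leq1$,
\begin{align}
\|e^{-itH}f\|_{L^2(\R\times B_R)}&\lesssim R^{1/2}\|f\|_{L^2}, && R\geq1,\label{smoothing}\\
\|e^{-itH}f\|_{L^4(\R,L^\infty(A_R))}&\lesssim R^{-3/4}(\ka^2R)^{-1/8}\|f\|_{\cH^7}, && R\geq2\ka^{-2}.
\label{disp}
\end{align}
\end{lemma}
We also use the Christ-Kiselev lemma \cite{CK}: if $F\mapsto\int k(t,s)F(s)ds$ is bounded from
$L^2(\R,E_1)$ to $L^4(\R,E_2)$, where $E_1,E_2$ are Banach spaces, then so is
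$F\mapsto\int_{s<t}k(t,s)F(s)ds$, with a comparable norm.

\section{Reformulation, energy and local energy estimates}\label{secen}
Let $a=\sqrt{\rho K(\rho)}$ and $G=g(\rho)$, viewed as functions of $l$. Then $a(0)=G'(0)=1$ and $G(0)=0$.
As in \cite{BDD,AH}, irrotational solutions satisfy
\begin{equation}\label{EKl}
\left\{
\begin{array}{l}
\p_tl+u\cdot\n l+a\Delta\phi=0,\\[1mm]
\p_t\phi+\frac12|u|^2+G=\ka^2\big(a\Delta l+\frac12|\n l|^2\big).
\end{array}\right.
\end{equation}
The energy density $e=\frac12\rho|u|^2+\int_1^\rho g+\frac12\ka^2K|\n\rho|^2$ obeys
\begin{equation}\label{cons}
\p_te=\dv\big(\p_t\phi\,\rho u+\ka^2K\p_t\rho\,\n\rho\big),
\end{equation}
so $\cE=\int e\,dx$ is conserved.

\begin{lemma}\label{lemS}
If $\rho_0-1$ and $\phi_0$ are Schwartz functions, then $l$ and $\phi$ are bounded in the Schwartz class
on every compact interval $[0,T]\subset[0,T_{\max})$ on which $\|\rho-1\|_\infty$ is small.
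\end{lemma}
\begin{proof}
The criterion of theorem \ref{thloc} does not depend on $s$, so $U\in C([0,T],H^s)$ for all $s$. Suppose
that $\la x\ra^jU\in L^\infty L^2$ for some $j\geq0$. By interpolation,
$\la x\ra^{j-1/4}\p^\beta U\in L^\infty L^2$ for all $\beta$. We have $e\sim|U|^2$, and the flux in
\eqref{cons} is $O(|U|^2+|\n U|^2)$. Multiplying \eqref{cons} by $\min(\la x\ra,n)^{2j+1/2}$ and letting
$n\to\infty$ gives $\la x\ra^{j+1/4}U\in L^\infty L^2$. By induction $U$ is Schwartz, and then so is
$\phi$ by \eqref{EKl}.
\end{proof}

For an interval $I=[t_0,t_1]$ we set
\[
X(I)=\sup_{t\in I}\|U(t)\|_{\cH^{20}}+\sup_{R\geq1}R^{-1/2}\big\||U|_{20}\big\|_{L^2(I\times B_R)},\qquad
\cC(I)=\int_I\int|U|_{11}|U|_{20}^2\,dx\,dt .
\]
\emph{In this section the solution is Schwartz and $X(I)\leq c_0$, where $c_0$ is a small constant depending
only on $g$ and $K$.} By \eqref{sob}, $|U|_{11}$ is then small.

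\subsection{The gauged energy}
Let $D_t=\p_t+u\cdot\n$.

\begin{lemma}\label{lemcom}
Let $P$ be a homogeneous polynomial and let $\Gamma=P(\p)\Omega^\gamma$ have weight at most $20$. Set
$\Gamma_i=(\p_iP)(\p)\Omega^\gamma$, $\lambda=\Gamma l$ and $\va=\Gamma\phi$. Then
\begin{equation}\label{com}
\left\{
\begin{array}{l}
D_t\lambda+a\Delta\va+\n l\cdot\n\va+\sum_i\p_ia\,\Delta\Gamma_i\phi=F_1,\\[1mm]
D_t\va+G'\lambda-\ka^2\big(a\Delta\lambda+\n l\cdot\n\lambda+\sum_i\p_ia\,\Delta\Gamma_il\big)=F_2,
\end{array}\right.
\end{equation}
with $|F_1|+\ka|\n F_1|+|F_2|+|\n F_2|\lesssim|U|_{11}|U|_{20}$.
\end{lemma}
\begin{proof}
For $\Gamma=1$, the terms $F_1$ and $F_2$ are at least quadratic in $U$ and $\n l$, and the claim is clear.
Otherwise we apply the Leibniz rule to \eqref{EKl}. Write $v=\ka\n l$. The terms not displayed in
\eqref{com} are of the following kinds, where the weights of $\Gamma'$ and $\Gamma''$ add up to at most $20$.
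\begin{itemize}
\item $\Gamma'u\,\Gamma''\n l$ in $F_1$, and $\Gamma'u\,\Gamma''u$, $\Gamma'v\,\Gamma''v$ in $F_2$, where both
weights are at most $19$.
\item $\Gamma G(l)-G'\lambda$ in $F_2$. This is a sum of products of at least two factors $\Gamma'l$, each of
weight at most $19$.
\item $\Gamma'a\,\Gamma''\dv u$ in $F_1$ and $\ka\Gamma'a\,\Gamma''\dv v$ in $F_2$. Here $\Gamma'$ contains two
derivatives or one rotation, so $\Gamma''$ has weight at most $18$.
\end{itemize}
All these terms are admissible. Those of $F_1$ remain so after applying $\ka\n$, and those of $F_2$ after
applying $\n$. Indeed $\ka\n$ turns a factor $\Gamma'l$ into factors $\Gamma'v$ of no greater weight, and every
other factor that is differentiated has weight at most $19$.
\end{proof}

The third item is the reason for giving $\Omega$ the weight $2$.

\begin{prop}\label{propen}
For $t\in I$,
\[
\|U(t)\|_{\cH^{20}}^2\lesssim\|U(t_0)\|_{\cH^{20}}^2+\cC([t_0,t]).
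\]
\end{prop}
\begin{proof}
Take $\Gamma=\Delta^j\Omega^\gamma$ with $j+|\gamma|\leq10$. The two sums in \eqref{com} become
$2j\n a\cdot\n\va$ and $2j\n a\cdot\n\lambda$. Let $b=\rho a^{2j}$, which is the square of the gauge of
\cite{BDD,AH}. Since $\n\rho/\rho=\n l/a$,
\[
\cA f:=\frac ab\dv(b\n f)=a\Delta f+(\n l+2j\n a)\cdot\n f,
\]
and \eqref{com} reads
\[
D_t\lambda+\cA\va=F_1,\qquad D_t\va+G'\lambda-\ka^2\cA\lambda=F_2 .
\]
Define
\[
E_\Gamma=\frac12\int b\Big(|\n\va|^2+\ka^2|\n\lambda|^2+\frac{G'}a\lambda^2\Big)dx .
\]
Both $D_tl$ and the coefficients of $[D_t,\n]$ are $O(|\n u|)$. Therefore
\[
\frac{dE_\Gamma}{dt}=\int b\Big(\n\va\cdot\n D_t\va+\ka^2\n\lambda\cdot\n D_t\lambda
+\frac{G'}a\lambda D_t\lambda\Big)dx+O\Big(\int|\n u||U|_{20}^2dx\Big).
\]
Using $\int b\n f\cdot\n h=-\int\frac ba(\cA f)h$, the terms that do not contain $F_1$ or $F_2$ add up to
\[
\int\frac ba\Big(\cA\va\,(G'\lambda-\ka^2\cA\lambda)+\ka^2\cA\lambda\,\cA\va-G'\lambda\,\cA\va\Big)dx=0 .
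\]
The other terms are $O(\int|U|_{11}|U|_{20}^2)$ by lemma \ref{lemcom}. Finally
$\sum_\Gamma E_\Gamma\sim\|U\|_{\cH^{20}}^2$, and we integrate in time.
\end{proof}

\subsection{Local energy decay}
We begin with the linear system. For $R\geq1$ let
\[
m=\sqrt{R^2+|x|^2},\quad Y=\n m,\quad h=\frac{R^4}{4m^5},\quad\vartheta=\frac12\Delta m-h,\quad
\cD=Y\cdot\n+\vartheta,
\]
and $\cM_R[\lambda,\va]=\int\lambda\,\cD\va\,dx$. Uniformly in $R$ we have $|Y|\leq1$,
$|\n Y|+|\vartheta|\lesssim\la x\ra^{-1}$ and $|\n^2Y|+|\n\vartheta|\lesssim\la x\ra^{-2}$. Also
$h\gtrsim1/R$ on $B_R$.

\begin{lemma}\label{lemmor}
For real Schwartz functions, $\|\cD\va\|_{L^2}\leq\|\n\va\|_{L^2}$. If $\p_t\lambda+\Delta\va=N_1$ and
$\p_t\va+\lambda-\ka^2\Delta\lambda=N_2$, then
\begin{equation}\label{mor}
\frac d{dt}\cM_R[\lambda,\va]\geq\int h\big(\lambda^2+|\n\va|^2+\ka^2|\n\lambda|^2\big)dx
+\int\big(N_1\cD\va+\lambda\cD N_2\big)dx .
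\end{equation}
\end{lemma}
\begin{proof}
Set $y=R^2/m^2\in(0,1]$, so that $\vartheta=m^{-1}(1+y/2-y^2/4)$. From
$\dv(xm^{-j})=m^{-j}(3-j+jy)$ we find
\[
\dv(\vartheta Y)-\vartheta^2=m^{-2}\Big(\frac y2+3y^2-\frac54y^3-\frac{y^4}{16}\Big)\geq0 .
\]
The first claim follows, because
$\|\cD\va\|_{L^2}^2=\int|Y\cdot\n\va|^2+(\vartheta^2-\dv(\vartheta Y))\va^2$.

For the second, integrations by parts show that
$\frac d{dt}\cM_R-\int(N_1\cD\va+\lambda\cD N_2)$ is the integral of
\begin{multline*}
\n^2m(\n\va,\n\va)+\ka^2\n^2m(\n\lambda,\n\lambda)+h\big(\lambda^2+\ka^2|\n\lambda|^2-|\n\va|^2\big)\\
+\Big(-\frac14\Delta^2m+\frac12\Delta h\Big)\va^2+\ka^2\Big(-\frac14\Delta^2m-\frac12\Delta h\Big)\lambda^2 .
\end{multline*}
We conclude with $\n^2m\geq R^2m^{-3}\geq4h$, $\Delta^2m=-15R^4m^{-7}$ and $|\Delta h|\leq5R^4m^{-7}$.
\end{proof}

\begin{prop}\label{proploc}
We have
\begin{equation}\label{Xest}
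X(I)^2\lesssim\|U(t_0)\|_{\cH^{20}}^2+\cC(I).
\end{equation}
Moreover, for all $R\geq1$,
\begin{equation}\label{outgoing}
\frac1R\int_I\int_{B_R}|U|^2dx\,dt\lesssim\big|\cE-\cM_R[\rho-1,\phi](t_0)\big|+X(I)^3 .
\end{equation}
\end{prop}
\begin{proof}
\textbf{The undifferentiated equation.} Let $\sigma=\rho-1$ and $\widetilde K=K-1$. The pair $(\sigma,\phi)$
solves the system of lemma \ref{lemmor} with
\[
N_1=-\dv(\sigma u),\qquad N_2=-\tfrac12|u|^2-(g(\rho)-\sigma)+\ka^2\nu,\qquad
\nu=\widetilde K\Delta\sigma+\tfrac12K'|\n\sigma|^2 .
\]
Since $u$ is irrotational, $N_1u+\sigma\n N_2=\dv\mathbb T$, where
\[
\mathbb T=-\sigma u\otimes u-\ka^2\widetilde K\n\sigma\otimes\n\sigma
+\Big(\ka^2\sigma\nu+\frac{\ka^2}2\widetilde K|\n\sigma|^2-\int_0^\sigma s\,(g'(1+s)-1)ds\Big)\mathrm{Id}.
\]
This tensor is $O(|U|_1^3)$. Using \eqref{sob} and $\|\phi\|_\infty\lesssim\|u\|_{H^1}$, we obtain
\begin{align*}
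\Big|\int N_1\cD\phi+\sigma\cD N_2\Big|
&=\Big|\int-\n Y:\mathbb T+\sigma u\cdot\n(\vartheta\phi)+\vartheta\sigma N_2\Big|\\
&\lesssim\int\frac{|U|_1^3}{\la x\ra}+\frac{|\phi||U|^2}{\la x\ra^2}
\lesssim X(I)\int\frac{|U|_1^2}{\la x\ra^2}.
\end{align*}
Summing over the shells, the time integral of this quantity is $O(X(I)^3)$. Hence \eqref{mor} gives
\begin{equation}\label{zero}
\frac1R\int_I\int_{B_R}|U|^2\lesssim\cM_R[\sigma,\phi](t_1)-\cM_R[\sigma,\phi](t_0)+CX(I)^3 .
\end{equation}
By lemma \ref{lemmor},
\[
\cM_R[\sigma,\phi](t_1)\leq\tfrac12\big(\|\sigma(t_1)\|_{L^2}^2+\|u(t_1)\|_{L^2}^2\big)\leq\cE+CX(I)^3 .
\]
This proves \eqref{outgoing}.

\medskip\noindent
\textbf{The differentiated equations.} Let $\Gamma=\p^\beta\Omega^\gamma\neq1$ have weight at most $20$. If
$\beta\neq0$ then $|\va|\lesssim|U|_{20}$. If $\beta=0$ we use $|\Omega f|\leq|x||\n f|$. In both cases
\begin{equation}\label{hardy}
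|\va|/\la x\ra+|\n\va|+|\lambda|+\ka|\n\lambda|\lesssim|U|_{20}.
\end{equation}
By \eqref{com}, the pair $(\lambda,\va)$ solves the system of lemma \ref{lemmor} with
\begin{align*}
N_1&=-u\cdot\n\lambda-(a-1)\Delta\va+f_1,\\
N_2&=-u\cdot\n\va-(G'-1)\lambda+\ka^2(a-1)\Delta\lambda+F_2+\ka f_2,
\end{align*}
where $|f_1|+|f_2|\lesssim|U|_{11}|U|_{20}$. We claim that the last integral in \eqref{mor} is
$O(\int|U|_{11}|U|_{20}^2)$. Let $\cD^*=-Y\cdot\n+\vartheta-\Delta m$ be the adjoint of $\cD$. Each term is
handled with \eqref{hardy}, as follows.
\begin{itemize}
\item The two transport terms add up to
$\int\lambda\big(\dv u\,\cD\va+[u\cdot\n,\cD]\va\big)$, and
$[u\cdot\n,\cD]=(u\cdot\n Y-Y\cdot\n u)\cdot\n+u\cdot\n\vartheta$.
\item The terms with $a-1$ are $-\int(a-1)\Delta\va\,\cD\va$ and
$\ka^2\int(a-1)\Delta\lambda\,\cD^*\lambda$. For $Z=(a-1)Y$ we have
\[
\int\Delta f\,Z\cdot\n f=\int\tfrac12\dv Z\,|\n f|^2-\n Z(\n f,\n f).
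\]
One integration by parts also removes the second derivatives from the parts of order zero of $\cD$ and $\cD^*$.
\item The term $\int(G'-1)\lambda\,\cD^*\lambda$ is $O(\int|U|_1\lambda^2)$ after an integration by parts.
\item The terms $\int f_1\cD\va$, $\int\lambda\cD F_2$ and $\int f_2\,\ka\cD^*\lambda$ are bounded directly.
\end{itemize}
This proves the claim. We integrate \eqref{mor} in time, use
$|\cM_R|\leq\|\lambda\|_{L^2}\|\n\va\|_{L^2}$, sum over $\Gamma$ and add \eqref{zero}. The result is
\[
\frac1R\int_I\int_{B_R}|U|_{20}^2\lesssim\sup_I\|U\|_{\cH^{20}}^2+\cC(I)+X(I)^3 .
\]
With proposition \ref{propen} and $c_0$ small, this gives \eqref{Xest}.
\end{proof}

\section{Global well-posedness under the logarithmic condition}\label{seclog}
We measure the low derivatives of the solution shell by shell:
\[
S_R(I)=R^{3/4}\big\||U|_{11}\big\|_{L^4(I,L^\infty(A_R))},\qquad S(I)=\sum_{R\geq1}S_R(I).
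\]
On a bounded interval, \eqref{sob} gives $S_R(I)\lesssim R^{-1/4}|I|^{1/4}X(I)$, so $S(I)$ is finite.

\begin{prop}\label{propS}
Under the assumptions of section \ref{secen}, and writing $X,S,S_R$ for $X(I),S(I),S_R(I)$,
\begin{gather}
\cC(I)\lesssim SX^2,\label{CS}\\
\big\|e^{it_1H}\Psi(t_1)-e^{it_0H}\Psi(t_0)\big\|_{\cH^{18}}\lesssim SX,\label{scat}\\
S_R\lesssim X\ \text{ for all }R\geq1,\qquad\qquad\sum_{R\geq2\ka^{-2}}S_R\lesssim X+SX.\label{shells}
\end{gather}
\end{prop}
\begin{proof}
Interpolating between the two parts of $X$, we have for $2\leq s\leq\infty$
\begin{equation}\label{Ls}
\big\||U|_{20}\big\|_{L^s(I,L^2(B_{4R}))}\lesssim R^{1/s}X .
\end{equation}
With $s=4$ and \eqref{sob}, this gives $S_R\lesssim X$. With $s=8/3$ and H\"older's inequality, it gives
\[
\int_I\int_{A_R}|U|_{11}|U|_{20}^2\lesssim R^{-3/4}S_R\,\big(R^{3/8}X\big)^2=S_RX^2,
\]
which proves \eqref{CS}.

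By \eqref{EKl}, $\p_t\Psi+iH\Psi=\la\ka D\ra N_1+i|D|N_2$, where now
\[
N_1=-u\cdot\n l-(a-1)\dv u,\qquad
N_2=-\tfrac12|u|^2-(G-l)+\ka^2\big((a-1)\Delta l+\tfrac12|\n l|^2\big).
\]
The right-hand side can be written $Q(D)F$ with $F=(N_1,\ka\n N_1,\n N_2)$. The entries of $Q(D)$ are
$\la\ka D\ra^{-1}$, $\ka\p_i\la\ka D\ra^{-1}$ and $\p_i|D|^{-1}$, up to constants. These multipliers are bounded
on every $\cH^j$ uniformly in $\ka$. The components of $U$ are real or imaginary parts of the same multipliers
applied to $\Psi$.

The derivatives of $F$ of weight at most $18$ are admissible, so $|F|_{18}\lesssim|U|_{11}|U|_{20}$. Let
$1=\sum\chi_{R'}$ be a smooth radial dyadic partition of unity, with $\chi_{R'}$ supported in
$A_{R'/2}\cup A_{R'}$ (in $A_1$ if $R'=1$). From \eqref{Ls} with $s=4$,
\begin{equation}\label{source}
\sum_{R'}R'^{1/2}\|\chi_{R'}F\|_{L^2(I,\cH^{18})}
\lesssim\sum_{R'}R'^{1/2}\,R'^{-3/4}S_{R'}\,R'^{1/4}X=SX .
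\end{equation}
The operators $\p^\beta\Omega^\gamma$ commute with $H$ and do not enlarge supports. The dual of
\eqref{smoothing} therefore shows that
\begin{equation}\label{dual}
\Big\|\int e^{isH}Q(D)f(s)\,ds\Big\|_{\cH^{18}}\lesssim R'^{1/2}\|f\|_{L^2\cH^{18}}
\qquad\text{if $f$ is supported in }\R\times B_{2R'}.
\end{equation}
Now \eqref{scat} follows from Duhamel's formula and \eqref{source}.

Finally let $R\geq2\ka^{-2}$. We compose \eqref{dual} with \eqref{disp}, applied to the derivatives of weight at
most $11$. This is allowed since $11+7=18$. We then use the Christ-Kiselev lemma for each $R'$, and sum over
$R'$ with \eqref{source}. We obtain
\[
S_R\lesssim(\ka^2R)^{-1/8}\big(\|\Psi(t_0)\|_{\cH^{18}}+SX\big),
\]
and the sum over $R$ completes the proof of \eqref{shells}.
\end{proof}

Combining \eqref{Xest} and \eqref{CS}, we find constants $c_1,C_1>0$ such that
\begin{equation}\label{close}
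X(I)\leq c_0\ \text{ and }\ S(I)\leq c_1\quad\Longrightarrow\quad X(I)\leq C_1\|U(t_0)\|_{\cH^{20}} .
\end{equation}

\paragraph{End of the proof of theorem \ref{thlog}}
Suppose first that the data are Schwartz and nonzero, and let $\ve=\|U(0)\|_{\cH^{20}}$. The function
$t\mapsto X([0,t])$ is continuous, and it equals $\ve$ at $t=0$. We may assume $C_1\geq1$. As long as
$X\leq2C_1\ve$, \eqref{shells} gives
\[
S\lesssim\log(2/\ka)\,X+SX,\qquad\text{hence}\qquad S\lesssim\ve\log(2/\ka)\leq c .
\]
If $c$ is small enough, \eqref{close} improves the bound to $X\leq C_1\ve$. By continuity this bound holds on
$[0,T_{\max})$, and theorem \ref{thloc} shows that $T_{\max}=\infty$. Since $S(\R^+)$ is finite, dominated
convergence gives $S([t,\infty))\to0$ as $t\to\infty$. Scattering then follows from \eqref{scat}.

For general data, we approximate $(l,\phi)|_{t=0}$ by $C_c^\infty$ functions, using radial mollifiers and radial
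cut-offs. These commute with $\Omega$, and by Hardy's inequality the corresponding $U(0)$ converge in $\cH^{20}$.
The approximate solutions are bounded in $L^\infty\cH^{20}$, and their time derivatives are bounded in
$L^\infty H^{18}$. A subsequence converges locally uniformly, together with its derivatives of order at most $11$,
to a global solution. This is the solution of theorem \ref{thloc} by uniqueness. The bounds on $X(\R^+)$ and
$S(\R^+)$ pass to the limit. The proof of \eqref{scat} uses only Duhamel's formula, so it applies to the limit,
which therefore scatters. \qed

\medskip
Corollary \ref{corGP} follows by taking $K=1/\rho$ and $g=\rho-1$, setting $\psi=\sqrt\rho\,e^{i\phi/2\ka}$, and
dilating \eqref{GP}.

\section{The Burgers regime}\label{secbur}
From now on the data are \eqref{data}, supported in $B_{r_0}$, and $0<\tau<\tau_*$ is fixed. Constants may depend
on $\tau$, $\sigma_0$ and $\phi_0$.

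\subsection{The approximate solution}
The construction is a variant of the one of John and H\"ormander. Let $\phi^L$ solve the wave equation with data
$(\phi^L,\p_t\phi^L)|_{t=0}=(\phi_0,-\sigma_0)$. It is supported in $|r-t|\leq r_0$. For
$t\geq t_\sharp:=3r_0+2$ it has the form
\[
\phi^L=r^{-1}\Phi(r-t,\omega,1/r),
\]
where $\Phi$ is smooth up to $1/r=0$ and $\Phi(q,\omega,0)=V_0(q,\omega)$; see \cite[section 6.2]{Hor}.

Let $V(s,q,\omega)=\int_{-\infty}^qw(s,q',\omega)dq'$ for $0\leq s\leq\tau$. Smooth solutions of \eqref{burgers}
preserve both the condition $w=0$ for $|q|\geq r_0$ and the integral $\int w\,dq=0$. Hence $V$ is smooth and
supported in $|q|\leq r_0$. Take a smooth function $\chi$ equal to $0$ for $t\leq t_\sharp$ and to $1$ for
$t\geq t_\sharp+1$. For $0\leq t\leq e^{\tau/\ve}$ we define
\[
\bar\phi=\ve\phi^L+\frac{\ve\chi(t)}r\big(V(\ve\log t,r-t,\omega)-V_0(r-t,\omega)\big),\qquad\bar u=\n\bar\phi,
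\]
and we define $\bar\rho$ by Bernoulli's law $g(\bar\rho)=-\p_t\bar\phi-\frac12|\bar u|^2$. Let $\bar U$ be built
from $(\bar\rho,\bar u)$ in the same way as $U$.

\begin{lemma}\label{lemapp}
For $\ve$ small and $0\leq t\leq e^{\tau/\ve}$, the functions $\bar\phi$ and $\bar U$ are supported in
$|r-t|\leq r_0$, and
\begin{equation}\label{appbound}
|\bar\phi|+|\bar U|_{20}\lesssim\ve/\la t\ra,\qquad\|\bar U(t)\|_{\cH^{20}}\lesssim\ve .
\end{equation}
For $t\geq t_\sharp+1$,
\begin{equation}\label{appform}
(\bar\rho-1,\bar u)=\frac\ve r\,w(\ve\log t,r-t,\omega)\,(1,\omega)+O(\ve t^{-2}),\end{equation}
and the remainder has first derivatives of the same size. Finally
\[
\p_t\bar u+\bar u\cdot\n\bar u+\n g(\bar\rho)=0,\qquad\p_t\bar\rho+\dv(\bar\rho\bar u)=\mathcal R,\qquad
\|\mathcal R\|_{L^1_tL^2_x}\lesssim\ve^2,
\]
and at $t=0$ we have $\bar u=u_0$ and $\|\bar\rho-\rho_0\|_{L^2}\lesssim\ve^2$.
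\end{lemma}
\begin{proof}
For $t\geq t_\sharp+1$ we have $\bar\phi=\ve r^{-1}V+O(\ve t^{-2})$, and this remains true after applying any
number of $\p_t$, $\p_x$ and $\Omega$. The support has volume $O(\la t\ra^2)$. All the assertions follow from this
and from the definitions, except the bound on $\mathcal R$.

Expanding Bernoulli's law, we get
\[
\mathcal R=(\Delta-\p_t^2)\bar\phi-2\n\bar\phi\cdot\n\p_t\bar\phi-\p_t\bar\phi\,\Delta\bar\phi
-g''(1)\p_t\bar\phi\,\p_t^2\bar\phi+O(\ve^3\la t\ra^{-3}).
\]
The difference $V-V_0$ and its derivatives in $(q,\omega)$ are $O(\ve\log t)$. In particular
$\mathcal R=O(\ve^2)$ for $t\leq t_\sharp+1$. For later times we use
\[
(\Delta-\p_t^2)(r^{-1}f)=r^{-1}(\p_r^2-\p_t^2)f+r^{-3}\Delta_{\Sp}f,
\]
which gives
\[
(\Delta-\p_t^2)\bar\phi=\frac{2\ve^2}{rt}\p_\tau w+O(\ve^2t^{-3}\log t).
\]
The three quadratic terms add up to $(3+g''(1))\ve^2r^{-2}w\,\p_qw+O(\ve^2t^{-3})$. Since $|r-t|\leq r_0$, the
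leading terms cancel by \eqref{burgers}. Thus $\|\mathcal R(t)\|_{L^2}\lesssim\ve^2\la t\ra^{-2}\log(2+t)$, which is
integrable.
\end{proof}

\subsection{Bounds up to the dispersive time}
\begin{prop}\label{propbur}
There exist $M,\ve_0>0$ such that, if $\ka\leq\ve\leq\ve_0$ and
$T\leq\min(e^{\tau/\ve},\ve\ka^{-2})$, then $T<T_{\max}$ and $X([0,T])\leq M\ve$. Moreover, on $[0,T]$,
\begin{equation}\label{diff}
\|U-\bar U\|_{L^2}\lesssim M\ve^2,\qquad\la x\ra|U-\bar U|_{11}\lesssim M\ve^{6/5}.
\end{equation}
\end{prop}
\begin{proof}
Assume that $X([0,t_1])\leq M\ve\leq c_0$ for some $t_1\leq T$, with $M\geq1$. In this proof the implicit constants
do not depend on $M$.

We view $(\rho,u)$ as a solution of the Euler equations with the capillary force $f$, which satisfies
$\|f\|_{L^2}\lesssim\ka^2M\ve$. We compare it with $(\bar\rho,\bar u)$ by the relative energy method \cite{Daf}.
Let $\Pi'=g$, and for a function $k$ write $k(\rho|\bar\rho)=k(\rho)-k(\bar\rho)-k'(\bar\rho)(\rho-\bar\rho)$.
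A direct computation gives
\begin{multline*}
\frac d{dt}\int\frac\rho2|u-\bar u|^2+\Pi(\rho|\bar\rho)
=-\int\rho\,\n\bar u\,(u-\bar u,u-\bar u)+p(\rho|\bar\rho)\dv\bar u\\
+\int\rho f\cdot(u-\bar u)-g'(\bar\rho)(\rho-\bar\rho)\mathcal R .
\end{multline*}
By \eqref{appbound}, $\int_0^T\|\n\bar u\|_\infty dt\lesssim\ve\log(2+T)\lesssim1$. Gronwall's lemma yields
\[
\|(\rho-\bar\rho,u-\bar u)\|_{L^2}\lesssim\ve^2+\ka^2TM\ve\lesssim M\ve^2 .
\]
The last component of $U-\bar U$ is $O(\ka M\ve)=O(M\ve^2)$ in $L^2$. This proves the first bound of \eqref{diff}
on $[0,t_1]$. The second follows from \eqref{interp} and \eqref{sob}.

Next we treat the shells $R\leq T$ with the local energy, and the others with the $\cH^{20}$ norm. This gives
\[
\int_0^{t_1}\int\la x\ra^{-1}|U|_{20}^2\lesssim\log(2+T)\,M^2\ve^2\lesssim M^2\ve .
\]
Writing $|U|_{11}\leq|\bar U|_{11}+|U-\bar U|_{11}$, we deduce that for $t\leq t_1$
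\[
\cC([0,t])\lesssim\int_0^t\frac\ve{\la s\ra}\|U(s)\|_{\cH^{20}}^2ds+M^3\ve^{11/5}.
\]
By \eqref{Xest} and Gronwall's lemma,
\[
X([0,t_1])^2\leq C_2\big(\ve^2+M^3\ve^{11/5}\big),
\]
with $C_2\geq1$ independent of $M$. We choose $M^2=8C_2$, and then $\ve_0$ so that $M^3\ve_0^{1/5}\leq1$ and
$M\ve_0\leq c_0$. Then $X([0,t_1])\leq M\ve/2$. Continuity and theorem \ref{thloc} conclude the proof.
\end{proof}

\section{The dispersive regime, end of proof}\label{secend}
\subsection{Global existence below the threshold}
We prove point 1 of theorem \ref{thsharp}. If $\ka^2\geq\ve^3$, then $\ve\log(2/\ka)$ tends to $0$ with $\ve$, and
theorem \ref{thlog} applies. So we assume that $\ka^2<\ve^3$ and $\ve\log\ka^{-2}\leq\tau$, and we set
\[
T_1=\ve\ka^{-2},\qquad\text{so that}\qquad\ve^{-2}\leq T_1\leq e^{\tau/\ve}.
\]
Proposition \ref{propbur} applies with $T=T_1$. Its constant $M$ is now fixed, and implicit constants may depend on it.

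\paragraph{The wave is outgoing at time $T_1$}
Let $w_1=w(\ve\log T_1)$. By \eqref{appform} and \eqref{diff},
\begin{equation}\label{atT1}
\big\|(\rho-1,u)(T_1)-\ve r^{-1}w_1(r-T_1,\omega)(1,\omega)\big\|_{L^2}\lesssim\ve^2 .
\end{equation}
Since also $\ka\|\n\rho\|_{L^2}\lesssim\ve^2$, the energy is
\[
\cE=\ve^2\|w_1\|_{L^2(\R\times\Sp)}^2+O(\ve^3).
\]
Let $1\leq R\leq\ve T_1$. On the support of $w_1(r-T_1,\omega)$ we have $Y\cdot\omega=r/m=1+O(\ve^2)$. Hardy's
inequality gives, at time $T_1$,
\[
\|\vartheta\phi\|_{L^2}\lesssim\|\bar\phi/r\|_{L^2}+\|u-\bar u\|_{L^2}\lesssim\ve^2 .
\]
Hence $\cM_R[\rho-1,\phi](T_1)=\ve^2\|w_1\|_{L^2}^2+O(\ve^3)$ as well, and
\begin{equation}\label{saturate}
\big|\cE-\cM_R[\rho-1,\phi](T_1)\big|\lesssim\ve^3\qquad\text{for }1\leq R\leq\ve T_1 .
\end{equation}

\paragraph{The bootstrap}
Let $I=[T_1,t_1]$ and assume that $X(I)\leq2C_1M\ve$. We split $S(I)$ into three parts.

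\subparagraph{The case $8R\leq\ve T_1$}
By \eqref{outgoing} and \eqref{saturate}, $\|U\|_{L^2(I\times B_{8R})}\lesssim R^{1/2}\ve^{3/2}$. We apply
\eqref{interp} to $U$ multiplied by a radial cut-off that equals $1$ on $B_{4R}$ and is supported in $B_{8R}$.
With H\"older's inequality in time, this gives
\[
\big\||U|_{16}\big\|_{L^2(I\times B_{4R})}\lesssim R^{1/2}\ve^{3/10}\ve^{4/5}=R^{1/2}\ve^{11/10}.
\]
The same quantity is $O(\ve)$ in $L^\infty(I,L^2)$. Interpolating in time and using \eqref{sob}, we get
$S_R\lesssim\ve^{21/20}$. The number of these shells is $O(\log\ka^{-2})=O(1/\ve)$, so they contribute
$O(\ve^{1/20})$.

\subparagraph{The case $\ve T_1/8<R<2\ka^{-2}$}
There are $O(\log(1/\ve))$ such shells. By \eqref{shells} they contribute $O(\ve\log(1/\ve))$.

\subparagraph{The case $R\geq2\ka^{-2}$}
By \eqref{shells} these shells contribute $O(\ve+\ve S(I))$.

\medskip
Altogether, for $\ve$ small,
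\begin{equation}\label{Ssmall}
S(I)\lesssim\ve^{1/20}.
\end{equation}
Then \eqref{close} improves the assumption to $X(I)\leq C_1M\ve$. As in section \ref{seclog}, the solution is global,
it scatters, and \eqref{Ssmall} holds for $I=[T_1,\infty)$. This proves point 1, with $C_1M$ in place of $M$.

\subsection{The scattering state}
We prove point 2. Since $\ve\log\ka^{-2}\to\tau>0$, we have $\ka^2<\ve^3$ for $\ve$ small, and the previous
subsection applies with any fixed number in $(\tau,\tau_*)$ in place of $\tau$. By \eqref{scat} and \eqref{Ssmall},
\[
\big\|\Psi_+-e^{iT_1H}\Psi(T_1)\big\|_{L^2}\lesssim\ve^{21/20}.
\]
Let $W=\mathcal W[w(\tau)]$. We have $T_1\to\infty$ and $\ve\log T_1\to\tau$, so $w_1\to w(\tau)$ in $L^2$. Moreover
$\|\la\ka D\ra l-(\rho-1)\|_{L^2}\lesssim\ve^2$ at time $T_1$. Comparing \eqref{atT1} with \eqref{LP}, we find
\[
\big\|\ve^{-1}\Psi(T_1)-e^{-iT_1|D|}W\big\|_{L^2}\longrightarrow0 .
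\]
Finally $0\leq T_1(H(\xi)-|\xi|)\leq\ve|\xi|^3/2$. By dominated convergence, $e^{iT_1(H-|D|)}W\to W$ in $L^2$.
Hence $\ve^{-1}\Psi_+\to W$.

\subsection{Loss of uniform regularity above the threshold}
We prove point 3. Fix $0<\tau<\tau_*$ and let $T=e^{\tau/\ve}$. Since
$\liminf\ve\log\ka^{-2}\geq\tau_*>\tau$, we have $\ka\leq\ve$ and $\ka^2T\leq\ve$ for $\ve$ small, so proposition
\ref{propbur} applies. By \eqref{appform} and \eqref{diff}, uniformly in $x$,
\[
\ve^{-1}r\,\omega\cdot\p_ru(T,x)=\p_qw(\tau,r-T,\omega)+O(T^{-1}+\ve^{1/5}).
\]
Along the characteristics of \eqref{burgers}, $\p_qw=\p_q^2V_0/(1+\alpha\tau\p_q^2V_0)$. On the characteristic that
starts where $-\alpha\p_q^2V_0$ is maximal, this gives $|\p_qw(\tau)|=1/(|\alpha|(\tau_*-\tau))$. Therefore
\[
\liminf_{\ve\to0}\ \ve^{-1}\big\||x|\n u(T)\big\|_{L^\infty}\geq\frac1{|\alpha|(\tau_*-\tau)}.
\]
Since $\tau$ can be taken arbitrarily close to $\tau_*$, the supremum in point 3 divided by $\ve$ tends to infinity.
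By \eqref{sob}, so does $\ve^{-1}\sup_t\|U(t)\|_{\cH^{20}}$. The proof of theorem \ref{thsharp} is complete. \qed

\appendix
\section{The linear estimates}
We prove lemma \ref{lemlin}. As a function of $k=|\xi|$, the symbol $H(k)=k\sqrt{1+\ka^2k^2}$ satisfies
\[
H'(k)=\frac{1+2\ka^2k^2}{\sqrt{1+\ka^2k^2}}\geq1,\qquad
H''(k)=\frac{\ka^2k(3+2\ka^2k^2)}{(1+\ka^2k^2)^{3/2}}\gtrsim\ka^2\min(k,1).
\]

\paragraph{Proof of \eqref{smoothing}}
By Plancherel's theorem in $t$,
\[
\int_\R|e^{-itH}f(x)|^2dt=C\int_0^\infty\Big|\int_{\Sp}e^{ikx\cdot\omega}\widehat f(k\omega)d\omega\Big|^2
\frac{k^4\,dk}{H'(k)} .
\]
The trace estimate of Agmon and H\"ormander \cite{AgH} states that, for all $k,R>0$,
\[
\int_{B_R}\Big|\int_{\Sp}e^{ikx\cdot\omega}\eta(\omega)d\omega\Big|^2dx\lesssim Rk^{-2}\|\eta\|_{L^2(\Sp)}^2 .
\]
Together with $H'\geq1$, this gives \eqref{smoothing}.

\paragraph{Proof of \eqref{disp}}
Let $f=\sum_{\mu\in2^{\mathbb Z}}f_\mu$ be a radial Littlewood-Paley decomposition. For a function $f_\mu$ we set
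\[
v[f_\mu](t,s,\omega)=\int_0^\infty e^{i(sk-tH(k))}\widehat{f_\mu}(k\omega)\,k\,dk,
\]
so that, with $v=v[f_\mu]$,
\[
e^{-itH}f_\mu(x)=C\int_{\Sp}(\p_sv)(t,x\cdot\omega,\omega)\,d\omega .
\]
For $x=r\theta$, write $\omega=\zeta\theta+\sqrt{1-\zeta^2}\,\omega'$, where $\zeta\in[-1,1]$ and $\omega'$ runs over
the unit circle of $\theta^\perp$. Then $d\omega=d\zeta\,d\omega'$ and
\[
r\,(\p_sv)(t,r\zeta,\omega)=\frac d{d\zeta}\big[v(t,r\zeta,\omega)\big]-\p_\zeta\omega\cdot(\n_\omega v)(t,r\zeta,\omega).
\]
The factor $|\p_\zeta\omega|=(1-\zeta^2)^{-1/2}$ is integrable. We integrate in $\zeta$ and use Sobolev's embedding on
$\Sp$. As rotations commute with the Fourier transform, we obtain
\begin{equation}\label{plane}
r\,|e^{-itH}f_\mu(x)|\lesssim\sup_{s,\omega}\big(|v|+|\n_\omega v|\big)
\lesssim\sum_{|\gamma|\leq3}\big\|v[\Omega^\gamma f_\mu](t)\big\|_{L^2_\omega L^\infty_s}.
\end{equation}

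For fixed $\omega$, the function $v$ is a one-dimensional wave of frequency $\mu$, and
$\|v(0)\|_{L^2_{s,\omega}}=C\|f_\mu\|_{L^2}$. By van der Corput's lemma, the kernel of this one-dimensional evolution,
localized to $k\sim\mu$, is $O\big((\ka^2\min(\mu,1)|t|)^{-1/2}\big)$. The $TT^*$ argument and the
Hardy-Littlewood-Sobolev inequality then give
\[
\|v(\cdot,\cdot,\omega)\|_{L^4_tL^\infty_s}\lesssim(\ka^2\min(\mu,1))^{-1/4}\|v(0,\cdot,\omega)\|_{L^2_s}.
\]
By \eqref{plane} and Minkowski's inequality, for $R\geq2$,
\begin{equation}\label{A1}
\|e^{-itH}f_\mu\|_{L^4(\R,L^\infty(A_R))}\lesssim R^{-3/4}\big(\ka^2R\min(\mu,1)\big)^{-1/4}
\sum_{|\gamma|\leq3}\|\Omega^\gamma f_\mu\|_{L^2}.
\end{equation}
The sum of \eqref{A1} over $\mu\geq1$ is $O\big(R^{-3/4}(\ka^2R)^{-1/4}\|f\|_{\cH^7}\big)$.

For $\mu<1$ we have a second bound. By \eqref{plane} and the Cauchy-Schwarz inequality in $k$,
\[
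\|e^{-itH}f_\mu\|_{L^\infty(\R\times A_R)}\lesssim R^{-1}\mu^{1/2}\|f\|_{\cH^6}.
\]
By \eqref{sob} and \eqref{smoothing},
\[
\|e^{-itH}f_\mu\|_{L^2(\R,L^\infty(A_R))}\lesssim R^{-1/2}\|f\|_{\cH^5}.
\]
Interpolating, the left-hand side of \eqref{A1} is also $O\big(R^{-3/4}\mu^{1/4}\|f\|_{\cH^6}\big)$. Since
\[
\sum_{\mu<1}\min\big(\mu^{1/4},(\ka^2R\mu)^{-1/4}\big)\lesssim(\ka^2R)^{-1/8},
\]
the estimate \eqref{disp} follows. \qed

\end{document}
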